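\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,times}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\par\smallskip\noindent\emph{Proof.}}{\hfill$\square$\par\medskip}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\O{{\mathcal O}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\ve{\varepsilon}
\def\Jac{\operatorname{Jac}}
\def\ol#1{\overline{#1}}

\begin{document}
\title{Linear independence of points on Fermat curves and $p$-adic incomplete beta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Coleman, Tamagawa and Tzermias, a non-cuspidal point on the Fermat curve of degree $N\geq4$ has infinite order in the Jacobian. We prove that any $k$ distinct non-cuspidal complex points are linearly independent, provided that $N$ has a prime factor $p\geq 4k$ or is sufficiently large in terms of $k$. For prime degree the bound is optimal up to the constant. In particular, on all but finitely many Fermat curves the cusps form the only non-trivial torsion packet. The proof rests on a convergent series for the abelian integrals at a prime dividing $N$.
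\end{abstract}

\section{Introduction}
Rohrlich \cite{rohrlich} studied the $3N$ points with $xyz=0$, called the {\it cusps}, on the Fermat curve
\[
F_N:\ x^N+y^N+z^N=0 .
\]
He showed that their differences are torsion in the Jacobian $J_N$. Fix a cusp $P_0$ and embed $F_N$ in $J_N$ by $P\mapsto[P-P_0]$. The determination of the torsion points on $F_N$ was begun by Coleman \cite{coleman} and completed by Coleman, Tamagawa and Tzermias \cite{CTT}: for $N\geq 4$ they are exactly the cusps. Similar results for quotients of $F_N$ are due to Grant and Shaulis \cite{GS} and to Arul \cite{arul}.

These theorems concern one point at a time. The next case is that of the {\it torsion packets}, the classes for the equivalence relation ``$P-Q$ is torsion''. For $N\geq4$, only finitely many packets on $F_N$ have more than one element, by Baker and Poonen \cite{BP}. The results above determine the packet of the cusps, but do not say whether there is another one. More generally, for $k$ less than the genus, the Zilber--Pink conjecture predicts that the $k$-tuples of points which are linearly dependent in $J_N$ are not Zariski dense in $F_N^k$.

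\medskip

Our main result says that for large $N$ there are no dependent $k$-tuples other than the obvious ones.

\begin{thm}[Theorem \ref{main-thm}]\label{intro-thm1}
Let $k\geq1$. There is an integer $N_0(k)$ with the following property. Suppose that $N$ has a prime factor $p\geq4k$, or that $N\geq N_0(k)$. Then any $k$ distinct non-cuspidal points of $F_N(\C)$ are linearly independent over $\Z$ in $J_N(\C)$.
\end{thm}

There is no restriction on the fields of definition of the points, nor on the coefficients of a relation. For a prime $p\geq5$ there is a dependent set of at most $p-3$ non-cuspidal points on $F_p$ (Example \ref{sharp-exmp}), so the bound $k\leq p/4$ has the right order of magnitude. The case $k=2$ gives the following.

\begin{cor}[Corollary \ref{packet-cor}]
If $N$ has a prime factor $\geq11$, or if $N$ is sufficiently large, then the set of cusps is the only torsion packet on $F_N$ with more than one element.
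\end{cor}

Our proof gives no value for $N_0(k)$. Thus finitely many degrees, all of the form $2^a3^b5^c7^d$, are not covered by the corollary.

\medskip

For prime degree the method also applies to a single factor of the Jacobian. Recall that $J_p$ is isogenous to the product of the Jacobians of $p-2$ quotient curves $C_t$.

\begin{thm}[Theorem \ref{quot-thm}]\label{intro-thm2}
Let $p\geq5$ be a prime, and take $k$ non-cuspidal points of $F_p(\C)$ at which $(x^p:y^p:z^p)$ has distinct values. Then their images in $\Jac(C_t)$ are linearly independent for all but at most $110k^2$ values of $t$.
\end{thm}

As a consequence, if the Jacobian of a curve $Ax^p+By^p+Cz^p=0$ over $\Q$ has Mordell--Weil rank $\rho<\frac p2\lfloor\sqrt p/16\rfloor$, then the curve has at most $2\rho/p$ rational points with $xyz\ne0$ (Corollary \ref{twist-cor}).

\medskip

The proofs belong to the method of Chabauty and Coleman. The closest earlier work is that of McCallum \cite{mccallum}, who estimated abelian integrals on the curves $C_t$ at the bad prime $p$ in order to bound $F_p(\Q)$ under a rank hypothesis. Stoll \cite{stoll} used $p$-adic integrals to prove independence of rational points on almost all twists of a given curve. Here we have to treat points over arbitrarily ramified fields, which may be arbitrarily close to each other. This is possible because, at a prime dividing $N$, the integral of a suitable eigenform is a monomial times a series with integral coefficients, outside one residue class which moves with the eigenform. A linear relation can therefore be reduced to the residue field, where it contradicts a statement on plane interpolation.

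\bigskip

The series for the integrals is obtained in \S\ref{int-sect}. In \S\ref{dist-sect} we turn a relation among points into a relation among distributions on the plane. Theorem \ref{intro-thm1} is proved in \S\ref{ind-sect}. The applications and Theorem \ref{intro-thm2} are in \S\ref{app-sect}.

\section{Abelian Integrals on Fermat Curves}\label{int-sect}
\subsection{Definition}
Let $N\geq3$. We write $X=x^N$, $Y=y^N$ and $Z=z^N$, so that $X+Y+Z=0$ on $F_N$. Let $I$ be the set of triples $(a,b,c)$ of positive integers with $a+b+c=N$. For $(a,b,c)\in I$, the form
\[
\omega_{abc}:=x^ay^bz^c\,\frac{X\,dY-Y\,dX}{XYZ}
\]
is holomorphic on $F_N$. The definition is invariant under simultaneous cyclic permutations of $(x,y,z)$ and $(a,b,c)$.

Let $p$ be a prime, and let $\C_p$ be the completion of $\ol\Q_p$. For a holomorphic form $\omega$ on a smooth projective curve $C$ over $\C_p$, the {\it abelian integral} $\int_P^Q\omega$ is the value of $\omega$ on $\log[Q-P]$, where $\log$ is the logarithm of the $p$-adic Lie group $\Jac(C)(\C_p)$. We use the following two facts, which hold for any type of reduction (\cite[\S3]{KRZB}).
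\begin{itemize}
\item[(I1)] The integral defines a homomorphism $\Jac(C)(\C_p)\to\C_p$, and it is compatible with pull-back of forms under morphisms of curves.
\item[(I2)] Let $V\subset C^{\mathrm{an}}$ be an open subdomain isomorphic to an open disc, and let $\omega|_V=df$ with $f$ analytic on $V$. Then $\int_P^Q\omega=f(Q)-f(P)$ for all $P,Q\in V(\C_p)$.
\end{itemize}
For $P\in F_N(\C_p)$ we put
\[
B_{abc}(P):=\int_{P_0}^P\omega_{abc}.
\]
By Rohrlich's theorem this does not depend on the cusp $P_0$. Hence, if $\gamma$ is the automorphism $(x:y:z)\mapsto(\zeta_1x:\zeta_2y:z)$ with $\zeta_1^N=\zeta_2^N=1$, then
\begin{equation}\label{equiv-eq}
B_{abc}(\gamma P)=\zeta_1^a\zeta_2^b\,B_{abc}(P).
\end{equation}
In the chart $z=1$ one has $\omega_{abc}=X^{a/N-1}Y^{b/N-1}dX$ with $Y=-1-X$. Thus $B_{abc}$ is a $p$-adic incomplete beta function.

\subsection{A series for the integrals at primes dividing $N$}
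We work in the chart $z=1$, and put
\[
w:=x^ay^b,\qquad \ell:=aY-bX\in\Z[X],\qquad \theta:=\frac{NXY}{\ell}\,\frac{d}{dX}.
\]
From $w^N=X^aY^b$ one gets
\begin{equation}\label{theta-eq1}
\theta(w)=w,\qquad \omega_{abc}=\frac{N}{\ell}\,dw .
\end{equation}
Induction on $h\geq1$ shows
\begin{equation}\label{theta-eq2}
\theta^h(\ell^{-1})\in N^h\ell^{-2h-1}\Z[X],\qquad
\theta^h(X)\in N^hXY\ell^{-2h+1}\Z[X].
\end{equation}

\begin{thm}\label{series-thm}
Let $P=(x:y:1)\in F_N(\C_p)$ be a non-cuspidal point with $|x|,|y|\leq1$. Suppose $|\ell(P)|^2>|N|$. Then
\[
B_{abc}(P)=N\,w(P)\,\Psi(P),\qquad \Psi:=\sum_{h=0}^\infty(-\theta)^h(\ell^{-1}).
\]
\end{thm}
\begin{pf}
Let $X_*,Y_*,\ell_*,w_*$ be the values at $P$, and put $\ve:=|N|/|\ell_*|^2<1$. We have $|N|<|\ell_*|\leq\max(|a|,|b|)$, so the order of the character $\zeta_1^a\zeta_2^b$ is divisible by $p$. Hence there is an automorphism $\gamma$ as above which multiplies $w$ by a primitive $p$-th root of unity $\zeta$.

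The curve $w^N=X^aY^b$, $XY\ne0$, in the $(X,w)$-plane is smooth. Let $C$ be the smooth projective model of the component to which $F_N$ maps, and let $\pi:F_N\to C$ be the projection. The form $N\ell^{-1}dw$ is holomorphic on $C$, since its pull-back $\omega_{abc}$ is holomorphic. We construct a disc in $C$ containing $\pi(P)$ and $\pi(\gamma P)$, using the flow of $\theta$.

On the closed disc $|s-1|\leq|p|^{1/(p-1)}$, which contains $\zeta$, one has $|\log s|\leq|p|^{1/(p-1)}$. Choose a slightly larger open disc $D$ on which $|\log s|\leq\ve^{-1/2}|p|^{1/(p-1)}$. Then $|(\log s)^h/h!|\leq\ve^{-h/2}$ on $D$. By \eqref{theta-eq2} the series
\[
X(s):=X_*+\sum_{h=1}^\infty \theta^h(X)\big|_{X=X_*}\frac{(\log s)^h}{h!}
\]
converges uniformly on $D$, and $|X(s)-X_*|\leq\ve^{1/2}|X_*Y_*\ell_*|$. Consequently $X$, $Y$ and $\ell$, evaluated at $X(s)$, have the constant absolute values $|X_*|$, $|Y_*|$ and $|\ell_*|$.

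By construction $X(s)$ satisfies $s\,dX/ds=NXY/\ell$. This gives $X^aY^b=(w_*s)^N$ on $D$. Since $D$ is connected, we obtain an analytic map
\[
\phi:D\longrightarrow C^{\mathrm{an}},\qquad s\longmapsto(X(s),\,w_*s).
\]
It is a section of the function $w/w_*$, and hence an open immersion. One has $\phi(1)=\pi(P)$, and $\phi(\zeta)=\pi(\gamma P)$ because $\log\zeta=0$.

By \eqref{theta-eq2} the series $\Psi$ converges uniformly on $\phi(D)$. It satisfies $(1+\theta)\Psi=\ell^{-1}$, so that $d(Nw\Psi)=N\ell^{-1}dw$ by \eqref{theta-eq1}. Now (I1) and (I2) yield
\[
B_{abc}(\gamma P)-B_{abc}(P)=(\zeta-1)\,Nw_*\Psi(P).
\]
The left hand side equals $(\zeta-1)B_{abc}(P)$ by \eqref{equiv-eq}.
\end{pf}

\begin{rem}\label{chart-rem}
By cyclic symmetry the theorem holds in the charts $x=1$ and $y=1$ as well, with $\ell$ replaced by $bZ-cY$ and $cX-aZ$ respectively. These are equal to $aY-bX-NY$ and $aY-bX+NX$. Thus in every chart $w=x^ay^bz^c$ and $\ell\equiv aY-bX$ modulo $N$.
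\end{rem}

\begin{rem}
The constant of integration was determined by an operator which distinguishes the explicit primitive from the constants. Asakura \cite[\S5]{asakura} fixes the constant in a regulator formula in a similar way, with a monodromy operator in place of $\gamma$.
\end{rem}

\section{Distributions on the Plane}\label{dist-sect}
\subsection{Definition and basic properties}
Let $\kappa$ be a field, and let $Q$ be a $\kappa$-point of the affine plane with coordinates $\xi,\eta$. Let $\fn$ be the maximal ideal of the local ring at $Q$. A {\it distribution at $Q$ of order $\leq r$} is a linear form on this local ring which vanishes on $\fn^{r+1}$.

Suppose that $\lambda\ne0$ has order exactly $r$, and that the characteristic of $\kappa$ is $0$ or $>r$. In any local coordinates, $\lambda$ is a polynomial of degree $r$ in the two partial derivatives, followed by evaluation at $Q$. The homogeneous part of degree $r$ is a well-defined element $\sigma(\lambda)$ of the symmetric algebra of the tangent space. We call it the {\it symbol} of $\lambda$.

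\begin{lem}\label{op-lem}
Let $Q\ne(0,0)$, and let $\lambda\neq0$ be a distribution at $Q$ of order $r$. Suppose that the characteristic of $\kappa$ is $0$ or $>r+1$. Let
\begin{equation}\label{op-eq}
\delta=\alpha(\xi\partial_\xi+1)+\beta(\eta\partial_\eta+1),\qquad(\alpha,\beta)\in\kappa^2\setminus\{(0,0)\},
\end{equation}
and let $v=\alpha\xi\partial_\xi+\beta\eta\partial_\eta$ be its vector field. Then $\lambda\circ\delta$ is non-zero and has order $\leq r+1$. If $v(Q)\ne0$, then its order is $r+1$ and its symbol is $\sigma(\lambda)\cdot v(Q)$.
\end{lem}
\begin{pf}
The operator $\delta$ sends $\fn^{r+2}$ to $\fn^{r+1}$. The induced map $\fn^{r+1}/\fn^{r+2}\to\fn^r/\fn^{r+1}$ is the derivative along $v(Q)$. This settles the case $v(Q)\ne0$, the symmetric algebra being a domain.

Suppose $v(Q)=0$. By symmetry we may assume $\eta(Q)\ne0$. Then $\beta=0$ and $\xi(Q)=0$. The monomial $\xi^i(\eta-\eta(Q))^j$ is an eigenvector of $\delta$ with eigenvalue $\alpha(i+1)$, which is non-zero for $i\leq r$. Hence $\lambda\circ\delta\ne0$.
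\end{pf}

For a point $Q\in\P^2(\kappa)$ we always fix a standard affine chart containing $Q$. A distribution at $Q$ is applied to a homogeneous form by dehomogenizing in that chart.

\begin{lem}\label{sep-lem}
Let $Q_1,\ldots,Q_m\in\P^2(\kappa)$ be distinct, and let $\nu_i$ be a distribution at $Q_i$ of order $\leq r_i$. Let $d\geq\sum_i(r_i+1)-1$. If $\sum_i\nu_i(H)=0$ for all forms $H$ of degree $d$, then all $\nu_i$ vanish.
\end{lem}
\begin{pf}
Fix $i$. For $j\ne i$ choose a linear form $l_j$ which vanishes at $Q_j$ but not at $Q_i$. The forms $H=H_0\prod_{j\ne i}l_j^{r_j+1}$ are killed by $\nu_j$ for $j\ne i$. Since $\deg H_0\geq r_i$, they represent all jets of order $r_i$ at $Q_i$.
\end{pf}

\subsection{Reduction of a linear relation}\label{red-sect}
Let $p$ be a prime dividing $N$. Let $\O$ be the ring of integers of $\C_p$, with maximal ideal $\fm$ and residue field $\kappa$. Let $P_1,\ldots,P_k\in F_N(\C_p)$ be distinct non-cuspidal points. We consider a relation
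\begin{equation}\label{rel-eq}
\sum_{j=1}^k n_jB_{abc}(P_j)=0\quad\text{for all }(a,b,c)\in I,
\end{equation}
where $n_1,\ldots,n_k\in\C_p$ are not all zero.

Let $Q_1,\ldots,Q_m\in\P^2(\kappa)$ be the distinct reductions of the $P_j$. Let $S_i$ be the set of $j$ such that $P_j$ reduces to $Q_i$, and put $k_i:=\sharp S_i$. For each $i$ we choose a coordinate which does not vanish at $Q_i$, and normalize it to be $1$ at $Q_i$ and at all $P_j$ with $j\in S_i$. We write $X_i,Y_i\in\kappa$ for the values of $X,Y$ at $Q_i$. They are not both zero.

Let $R_i\subset\C_p^{S_i}$ be the $\O$-algebra generated by the coordinates, regarded as functions on $\{P_j\mid j\in S_i\}$. Each coordinate satisfies a monic equation of degree $k_i$ over $\O$, and the coordinates separate the points. Hence $R_i$ is a free $\O$-module of rank $k_i$. The algebra $\ol R_i:=R_i/\fm R_i$ is a quotient of the local ring of the plane at $Q_i$, and has dimension $k_i$. Therefore a linear form on $\ol R_i$ is a distribution at $Q_i$ of order $\leq k_i-1$.

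Put $M_{abc}:=x^{a-1}y^{b-1}z^{c-1}$. These are all the monomials of degree $N-3$.

\begin{lem}\label{red-lem}
Suppose that \eqref{rel-eq} holds and that $k\leq p$. Then there are linear forms $\lambda_i$ on $\ol R_i$, not all zero, such that
\begin{equation}\label{red-eq}
\sum_{i=1}^m\frac{\lambda_i(M_{abc})}{aY_i-bX_i}=0
\end{equation}
for every $(a,b,c)\in I$ for which all the denominators are non-zero.
\end{lem}
\begin{pf}
For $f\in R_i$ put
\[
\tilde\lambda_i(f):=\sum_{j\in S_i}n_j\cdot(xyz)(P_j)\cdot f(P_j).
\]
These linear forms are not all zero, as no $P_j$ is a cusp. After multiplying the $n_j$ by a common constant, we may assume that all $\tilde\lambda_i$ take values in $\O$, and that their reductions $\lambda_i$ are not all zero.

The $p$-th power of the maximal ideal of $\ol R_i$ is zero and $p$ divides $N$. Hence
\begin{equation}\label{const-eq}
X,\ Y\text{ and }Z\text{ are constants in }\ol R_i .
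\end{equation}
By Remark \ref{chart-rem}, the image of $\ell$ in $\ol R_i$ is therefore $aY_i-bX_i$. If this is non-zero, then $\ell$ is a unit of $R_i$ and Theorem \ref{series-thm} applies to all $P_j$ with $j\in S_i$. By \eqref{theta-eq2} the series $\Psi$ converges in $R_i$, and $\Psi\equiv\ell^{-1}$ modulo $NR_i$. Thus \eqref{rel-eq} reads $\sum_i\tilde\lambda_i(M_{abc}\Psi)=0$, and its reduction is \eqref{red-eq}.
\end{pf}

\section{Linear Independence of Points}\label{ind-sect}
\subsection{Degrees with a large prime factor}
\begin{thm}\label{prime-thm}
Let $p\geq4k$ be a prime dividing $N$. Then $k$ distinct non-cuspidal points of $F_N(\C_p)$ satisfy no relation \eqref{rel-eq}.
\end{thm}
\begin{pf}
Suppose that there is a relation, and let $\lambda_i$ be as in Lemma \ref{red-lem}.

We first clear the denominators in \eqref{red-eq}. Put $t_i:=(X_i:Y_i)\in\P^1(\kappa)$, and let $T$ be the set of these points. For $t=(X_t:Y_t)\in T$ consider the operator
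\[
\delta_t:=Y_t(x\partial_x+1)-X_t(y\partial_y+1)
\]
on forms of degree $N-3$. It multiplies $M_{abc}$ by $aY_t-bX_t$. After rescaling the $\lambda_i$, the $i$-th denominator in \eqref{red-eq} is the eigenvalue of $\delta_{t_i}$. The three operators $x\partial_x+1$, $y\partial_y+1$, $z\partial_z+1$ have sum $N=0$. Hence $\delta_t$ has the shape \eqref{op-eq} in each of the standard charts. The $\delta_t$ commute with each other.

Put $e_t:=2$ if $t\in\P^1(\F_p)$ or if $T=\{t\}$, and $e_t:=1$ otherwise. Let $D_i$ be the product $\prod_{t\in T}\delta_t^{e_t}$ with one factor $\delta_{t_i}$ removed. It has
\[
E:=\sum_{t\in T}e_t-1
\]
factors, and $1\leq E\leq2k-1$. We claim that
\begin{equation}\label{prime-eq1}
\sum_{i=1}^m\lambda_i(D_iG)=0\quad\text{for all forms }G\text{ of degree }N-3.
\end{equation}
We may take $G=M_{abc}$. If no $\delta_t$ kills $G$, then \eqref{prime-eq1} is a multiple of \eqref{red-eq}. Suppose that $\delta_t$ kills $G$. If $t\in\P^1(\F_p)$, then every $D_i$ contains the factor $\delta_t$. If $t\notin\P^1(\F_p)$, then $a\equiv b\equiv0$ modulo $p$, and every factor of every $D_i$ kills $G$. In both cases all terms of \eqref{prime-eq1} vanish. This proves the claim.

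\medskip

Next we lower the orders of the distributions $\lambda_i\circ D_i$. Write $N=qN'$, where $q$ is a power of $p$ and $p\nmid N'$. All $Q_i$ lie on the smooth curve
\[
\Gamma:\quad L:=x^{N'}+y^{N'}+z^{N'}=0 .
\]
The vector field $v_t=Y_tx\partial_x-X_ty\partial_y$ of $\delta_t$ satisfies $v_t(L)=N'(Y_tx^{N'}-X_ty^{N'})$. Hence it is transversal to $\Gamma$ at $Q_i$ unless $t$ is the point $t_i':=(x^{N'}:y^{N'})(Q_i)$. Note that $t_i$ is the image of $t_i'$ under the $q$-th power Frobenius. If $t'_i\in\P^1(\F_p)$, then $t_i'=t_i$ and $\delta_{t_i'}$ occurs exactly once in $D_i$. If $t_i'\notin\P^1(\F_p)$, then it occurs at most once by the choice of the $e_t$. In either case we can write
\[
D_i=\delta^{(0)}\delta^{(1)}\cdots\delta^{(E-1)},
\]
where the vector fields $v^{(1)},\ldots,v^{(E-1)}$ of the last $E-1$ factors are transversal to $\Gamma$ at $Q_i$.

Define a distribution $\nu_i$ at $Q_i$ by
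\[
\nu_i(H):=\lambda_i\bigl(D_i(L^{E-1}H)\bigr).
\]
The order of $\lambda_i\circ D_i$ is at most $k_i-1+E$, so the order of $\nu_i$ is at most $k_i$.

We show that $\nu_i\ne0$ whenever $\lambda_i\ne0$. Since $k_i-1+E\leq3k-2<p$, Lemma \ref{op-lem} applies to each factor of $D_i$ in turn. It shows that $\lambda_i\circ\delta^{(0)}\ne0$, and that
\[
\sigma(\lambda_i\circ D_i)=\sigma(\lambda_i\circ\delta^{(0)})\cdot v^{(1)}(Q_i)\cdots v^{(E-1)}(Q_i).
\]
Take local coordinates $(s,L)$ at $Q_i$. By transversality, the right hand side has degree $\geq E-1$ in $\partial_L$. It therefore contains a monomial $\partial_s^{r}\partial_L^{r'}$ with $r'\geq E-1$ and $r+r'<p$. Then $\lambda_i\circ D_i$ does not vanish on $s^rL^{r'}$, and so $\nu_i\neq0$.

\medskip

Finally, \eqref{prime-eq1} gives $\sum_i\nu_i(H)=0$ for all forms $H$ of degree $d:=N-3-N'(E-1)$. Since $p\geq4k$, we have
\[
d\ \geq\ N'(p-2k+2)-3\ \geq\ 2k-1\ \geq\ \sum_{i=1}^m(k_i+1)-1 .
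\]
By Lemma \ref{sep-lem} all $\nu_i$ vanish. Then all $\lambda_i$ vanish, which is a contradiction.
\end{pf}

\subsection{Degrees with a large prime power factor}
\begin{thm}\label{power-thm}
Fix a prime $p$ and an integer $k\geq1$. If $N$ is divisible by a sufficiently high power of $p$, then $k$ distinct non-cuspidal points of $F_N(\C_p)$ satisfy no relation \eqref{rel-eq}.
\end{thm}
\begin{pf}
Suppose the contrary. Then there is a sequence of counterexamples, indexed by $n=1,2,\ldots$, whose degrees $N_n$ tend to $0$ $p$-adically. We repeat the construction of \S\ref{red-sect} over a valuation ring of residue characteristic zero.

Fix a non-principal ultrafilter on the set of indices. The words ``almost all'' refer to it. Let $K$ be the corresponding ultrapower of $\C_p$. In this proof, $\O\subset K$ is the ring of classes of bounded sequences, and $\fm$ is the ideal of classes of sequences which tend to $0$ along the ultrafilter. Then $\O$ is a valuation ring of $K$ with maximal ideal $\fm$. Its residue field $\kappa$ has characteristic zero, and $N:=(N_n)$ belongs to $\fm$.

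The counterexamples define distinct points $P_1,\ldots,P_k\in\P^2(K)$ with $xyz\neq0$, and coefficients in $K$ which are not all zero. Let $Q_i\in\P^2(\kappa)$ and $S_i$ be as before. The mutual distances of the points $P_j$ with $j\in S_i$ tend to $0$. So there is a coordinate which, for almost all $n$, has maximal absolute value at each of these points. We normalize this coordinate to be $1$. We then define $R_i\subset K^{S_i}$, its reduction $\ol R_i$, and the linear forms $\lambda_i$ exactly as in \S\ref{red-sect}. They are not all zero.

Let $R_{i,n}\subset\C_p^{S_i}$ be the algebra generated over the ring of integers of $\C_p$ by the coordinates in the $n$-th counterexample. It is spanned by the monomials of degree $<k$ in each variable. Hence every sequence of elements of the $R_{i,n}$ defines an element of $R_i$. Conversely, every element of $R_i$ comes from such a sequence after multiplication by a fixed power of $p$. In particular $X,Y,Z\in R_i$. Likewise $M_{abc}\in R_i$, if $a,b\geq1$ are fixed integers and $c=N-a-b$.

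\medskip

We check that \eqref{const-eq} still holds. Write $x=x_*+\epsilon$ in $R_i$, where $x_*$ is the value at one of the points, and expand $X=(x_*+\epsilon)^N$. For $1\leq h<k$ the coefficient $\binom Nh=\frac Nh\binom{N-1}{h-1}$ lies in $\fm$. The sum of the terms with $h\geq k$ lies in $\epsilon^kR_i\subset\fm R_i$. Thus $X$ is a constant $X_i$ in $\ol R_i$. In the same way $Y$ and $Z$ are constants $Y_i$ and $Z_i$.

Fix $a,b\geq1$ such that $aY_i-bX_i\ne0$ for all $i$. Then $\ell$ is a unit of each $R_i$, so there is an integer $e\geq0$ with $p^e\ell^{-1}\in R_{i,n}$ for all $i$ and almost all $n$. For almost all $n$ we also have $|N_n|<|p|^{2e}$. Then Theorem \ref{series-thm} applies, and \eqref{theta-eq2} gives $\Psi-\ell^{-1}\in N_np^{-3e}R_{i,n}$. Hence $\Psi\equiv\ell^{-1}$ modulo $\fm R_i$, and \eqref{red-eq} holds for these $a,b$.

\medskip

By cyclic symmetry we may assume that $\lambda_1\ne0$ and that the chart chosen at $Q_1$ is $z=1$, so that $Z_1=1$. If $z(Q_i)=0$, then $M_{abc}=0$ in $\ol R_i$, being divisible by $z^k$. If $z(Q_i)\ne0$, then $z$ is a unit of $\ol R_i$ and
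\[
M_{abc}=Z_i\,z^{-3}\,\xi^{a-1}\eta^{b-1},\qquad \xi:=x/z,\quad\eta:=y/z .
\]
For the latter $i$ put $\lambda_i'(G):=Z_i\lambda_i(z^{-3}G)$. These are distributions at distinct points of the $(\xi,\eta)$-plane, and $\lambda_1'\ne0$.

Put $\delta_i:=Y_i(\xi\partial_\xi+1)-X_i(\eta\partial_\eta+1)$ for $1\leq i\leq m$, and $D_i:=\delta_i\prod_{j\ne i}\delta_j^2$. Then
\[
\sum_{z(Q_i)\ne0}\lambda_i'(D_iG)=0\quad\text{for all }G\in\kappa[\xi,\eta].
\]
Indeed, for a monomial $G$ this is a multiple of \eqref{red-eq}, unless some $\delta_j$ kills $G$, in which case all terms vanish. Lemma \ref{sep-lem} now gives $\lambda_1'\circ D_1=0$.

On the other hand, at each point of a Fermat curve at least two coordinates have maximal absolute value. Hence $Q_1\ne(0,0)$, and $\lambda_1'\circ D_1\ne0$ by Lemma \ref{op-lem}. This is a contradiction.
\end{pf}

\subsection{Main theorem}
\begin{thm}\label{main-thm}
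Let $k\geq1$. Suppose that $N$ has a prime factor $p\geq4k$, or that $N$ is at least a constant $N_0(k)$ depending only on $k$. Let $P_1,\ldots,P_k\in F_N(\C)$ be distinct non-cuspidal points. Then the classes $[P_j-P_0]$ are linearly independent over $\Z$ in $J_N(\C)$.
\end{thm}
\begin{pf}
If $N$ is large and all its prime factors are $<4k$, then $N$ is divisible by a high power of one of these finitely many primes. So under either hypothesis there is a prime $p$ to which Theorem \ref{prime-thm} or Theorem \ref{power-thm} applies. The points $P_0,\ldots,P_k$ are defined over a finitely generated field, which we embed in $\C_p$. By (I1), a non-trivial relation $\sum_jn_j[P_j-P_0]=0$ would give a relation \eqref{rel-eq}.
\end{pf}

\begin{exmp}\label{sharp-exmp}
Let $N\geq5$ be odd. The line $x+y+z=0$ contains exactly three cusps, and meets $F_N$ transversally at each of them. The remaining intersection is an effective divisor of degree $N-3$. By considering the function $(x+y+z)/z$, one sees that its support is a linearly dependent set of at most $N-3$ non-cuspidal points. For $N=5$ and $N=7$ the support consists of the two points $(\zeta_3^{\pm1}:\zeta_3^{\mp1}:1)$ studied by Gross and Rohrlich \cite{GR}. Thus for $k=2$ the condition $p\geq8$ cannot be weakened.
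\end{exmp}

\section{Application to torsion packets and rational points}\label{app-sect}
\subsection{Torsion packets and subgroups of small rank}
\begin{cor}\label{packet-cor}
Suppose that $N$ has a prime factor $\geq11$, or that $N\geq N_0(2)$. If $P\ne Q$ are points of $F_N(\C)$ and $[P-Q]$ is torsion, then $P$ and $Q$ are cusps.
\end{cor}
\begin{pf}
Otherwise the non-cuspidal points among $P,Q$ form a dependent set with one or two elements, contrary to Theorem \ref{main-thm}.
\end{pf}

\begin{cor}\label{rank-cor}
Let $N$ and $k$ be as in Theorem \ref{main-thm}.
\begin{enumerate}
\item[{\rm(i)}] A subgroup of $J_N(\C)$ of rank $\rho<k$ contains at most $\rho$ non-cuspidal points of $F_N$.
\item[{\rm(ii)}] A non-zero rational function on $F_N$ with at most $k$ distinct zeros and poles outside the cusps has none there.
\item[{\rm(iii)}] A plane curve of any degree meets $F_N$ either only in cusps, or in more than $k$ distinct non-cuspidal points.
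\end{enumerate}
\end{cor}
\begin{pf}
The first two assertions follow at once from Theorem \ref{main-thm}, the cusps being torsion. For (iii), let $G=0$ be a curve which does not contain $F_N$, and apply (ii) to $G/z^{\deg G}$.
\end{pf}

For an arbitrary curve of genus $g\geq2$ and arbitrary rank, the uniform Mordell--Lang theorem \cite{DGH}, \cite{kuhne} bounds the number of points in (i) by $c(g)^{1+\rho}$. In its range, the bound of (i) is attained by the subgroup generated by any $\rho$ non-cuspidal points.

\subsection{Quotients of prime degree}
Let $N=p\geq5$ be a prime. For each of the $p-2$ points $t=(a_0:b_0)\in\P^1(\F_p)$ with $a_0b_0(a_0+b_0)\ne0$, put
\[
\Lambda_t:=\{(a,b,c)\in\Z^3\mid a+b+c=0,\ ab_0\equiv ba_0\bmod p\}.
\]
Let $C_t$ be the quotient of $F_p$ whose function field is generated by the monomials with exponents in $\Lambda_t$. It has the affine equation $w^p=X^{a_0}Y^{b_0}$. The natural map $J_p\to\prod_t\Jac(C_t)$ is an isogeny (see \cite{GR}). Put $\Lambda'_t:=(0,0,p)+\Lambda_t$. The forms $\omega_{abc}$ with $(a,b,c)\in I\cap\Lambda_t'$ come from $C_t$.

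\begin{thm}\label{quot-thm}
Let $P_1,\ldots,P_k\in F_p(\C)$ be non-cuspidal points at which $(X:Y:Z)$ has distinct values. Then the images of $[P_1-P_0],\ldots,[P_k-P_0]$ in $\Jac(C_t)$ are linearly independent over $\Z$ for all but at most $110k^2$ values of $t$.
\end{thm}
\begin{pf}
We may assume $p>110k^2$. Embed a field of definition in $\C_p$, and let $Q_i$, $S_i$ and $t_i=(X_i:Y_i)$ be as before. The points $Q_i$ lie on the line $x+y+z=0$, so the $t_i$ are distinct.

Use the norm $\max(|a|,|b|,|c|)$ on the plane $a+b+c=0$. Up to sign there are $12k(8k+1)\leq108k^2$ non-zero integral vectors of norm $\leq8k$. Each of them lies in at most one $\Lambda_t$. It is therefore enough to treat those $t$ which differ from all $t_i$, and for which every non-zero vector of $\Lambda_t$ has norm $>8k$. Suppose that there is a non-trivial relation in $\Jac(C_t)$, with coefficients $n_j$. Then the equality in \eqref{rel-eq} holds for all $(a,b,c)\in I\cap\Lambda'_t$.

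\medskip

We reduce this relation as in Lemma \ref{red-lem}, but with smaller rings $R_i$. Call $i$ {\it interior} if $xyz\neq0$ at $Q_i$. In this case we use the chart $z=1$. We let $R_i\subset\C_p^{S_i}$ be generated over $\O$ by the monomials with exponents in $\Lambda_t$, and put $s_i:=1$.

If $x(Q_i)=0$, we also use the chart $z=1$. Choose an integer $b_1>0$ with $(1:b_1)=t$, put $s_i:=xy^{b_1}$, and let $R_i$ be generated by $s_i$ and $X$. Here $Y=-1-X$ is a unit and $s_i^p=XY^{b_1}$. Hence in $\ol R_i$ we have $s_i^k=0$, $X=0$ and $Y=-1$. So $\ol R_i$ is generated by $s_i$, and
\begin{equation}\label{quot-eq1}
x^ay^bz^c/s_i=s_i^{a-1}Y^{(b-ab_1)/p}=\pm s_i^{a-1}\quad\text{in }\ol R_i
\end{equation}
for $(a,b,c)\in I\cap\Lambda_t'$. The cases $y(Q_i)=0$ and $z(Q_i)=0$ are obtained by cyclic permutation.

In all cases $R_i$ contains $X,Y,Z$, and so it has rank $k_i$ by the hypothesis on the points. If $(a,b)\equiv\tau(a_0,b_0)$ with $\tau\in\F_p^\times$, then $\ell=\tau\ell_0$ in $\ol R_i$, where $\ell_0:=a_0Y-b_0X$. This is a unit because $t\ne t_i$. Now rescale and reduce the linear forms $f\mapsto\sum_{j\in S_i}n_js_i(P_j)f(P_j)$, and compose them with multiplication by $\ell_0^{-1}$. By Theorem \ref{series-thm} we obtain linear forms $\lambda_i$ on $\ol R_i$, not all zero, such that
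\begin{equation}\label{quot-eq2}
\sum_i\lambda_i(x^ay^bz^c/s_i)=0\quad\text{for all }(a,b,c)\in I\cap\Lambda_t'.
\end{equation}

\medskip

We first show that $\lambda_i=0$ for interior $i$. Since $\Lambda_t$ has rank two, it has a basis $\mathbf e_1,\mathbf e_2$ which attains the successive minima $\mu_1\leq\mu_2$. In the coordinates $(a,b)$ the lattice has covolume $p$ and the unit ball has area $3$. Minkowski's second theorem gives $\mu_1\mu_2\leq4p/3$, whence $\mu_2<p/(6k)$.

Choose $\mathbf m\in\Lambda_t'$ within distance $\mu_2$ of $(p/3,p/3,p/3)$. All the points
\[
\mathbf m+h_1\mathbf e_1+h_2\mathbf e_2,\qquad h_1,h_2\geq0,\quad h_1+h_2\leq k-1,
\]
have coordinates $>p/6>k$. For these exponents only the interior $i$ contribute to \eqref{quot-eq2}, by \eqref{quot-eq1}. Let $w_1,w_2$ be the monomials with exponents $\mathbf e_1,\mathbf e_2$. Their values distinguish the interior $Q_i$, because they determine $t_i$. Hence $w_1,w_2$ generate the product of the interior $\ol R_i$. This algebra has dimension $\leq k$, so it is spanned by the $w_1^{h_1}w_2^{h_2}$ with $h_1+h_2\leq k-1$. The monomial with exponent $\mathbf m$ is a unit in it. Therefore $\lambda_i=0$ for all interior $i$.

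Finally let $x(Q_i)=0$, which happens for at most one $i$. For $1\leq a\leq k$, let $b$ be the integer with $0<b<p$ and $(a:b)=t$, and put $c:=p-a-b>-k$. The vectors $(a,b,-a-b)$ and $(a,-a-c,c)$ belong to $\Lambda_t$ and so have norm $>8k$. This forces $b>k$ and $c>k$. Now \eqref{quot-eq1} and \eqref{quot-eq2} give $\lambda_i(s_i^{a-1})=0$, and hence $\lambda_i=0$. The other two coordinate lines are treated in the same way. Thus all $\lambda_i$ vanish, which is a contradiction.
\end{pf}

\subsection{Rational points on twisted Fermat curves}
\begin{cor}\label{twist-cor}
Let $K$ be a field of characteristic zero and $p\geq5$ a prime. Let $V$ be the curve $Ax^p+By^p+Cz^p=0$ with $A,B,C\in K^\times$, and let $\rho$ be the rank of $\Jac(V)(K)$. Let $\Sigma$ be the set of values of $(x^p:y^p:z^p)$ at the points of $V(K)$ with $xyz\ne0$. Then
\[
\rho\ \geq\ k\,(p-2-110k^2)\quad\text{for every integer }k\text{ with }0\leq k\leq\sharp\Sigma .
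\]
In particular, if $\rho<\frac p2\lfloor\sqrt p/16\rfloor$, then $\sharp\Sigma\leq2\rho/p$.
\end{cor}
\begin{pf}
Over $\ol K$ a diagonal change of coordinates identifies $V$ with $F_p$. The quotients $V_t$ corresponding to the $C_t$ are defined over $K$, and so is the isogeny $\Jac(V)\to\prod_t\Jac(V_t)$. Each $V_t$ has a unique point with $X=0$. This point is $K$-rational, and we take it as the base point.

Choose $k$ points of $V(K)$ representing distinct elements of $\Sigma$. They are defined, together with $V$, over a finitely generated field, which embeds in $\C$. By Theorem \ref{quot-thm}, the rank of $\Jac(V_t)(K)$ is $\geq k$ for all but at most $110k^2$ values of $t$. This proves the inequality.

For the last assertion put $k_0:=\lfloor\sqrt p/16\rfloor$. The hypothesis implies $k_0\geq1$, that is, $p>256$. For $k:=\min(\sharp\Sigma,k_0)$ we have $p-2-110k^2\geq p/2$, and hence $\rho\geq kp/2$. It follows that $k<k_0$, so that $\sharp\Sigma=k\leq2\rho/p$.
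\end{pf}

\end{document}
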